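# The Gromov–Hausdorff limit of a maximally degenerate family of Calabi–Yau manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the collapsing conjecture of Kontsevich–Soibelman and Gross–Wilson in every dimension. The rescaled Ricci-flat metrics of a polarized maximal degeneration converge in the Gromov–Hausdorff sense, and the limit is bi-Hölder homeomorphic to the essential skeleton. Outside a closed set of Hausdorff codimension at least two, the limit is an integral affine manifold with a smooth Monge–Ampère metric. Over this regular part the collapse is smoothly asymptotic to a semi-flat torus fibration.

## 1. Introduction

Gross and Siebert [GS] construct a degeneration of Calabi–Yau manifolds from an integral affine manifold with singularities in codimension two. Their program is motivated by a conjecture in the opposite direction, due to Kontsevich–Soibelman [KS1, KS2] and Gross–Wilson [GW]. It says that the Ricci-flat metrics of *every* maximal degeneration collapse to such an affine manifold.

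Let $\mathcal X\to\mathbb D$ be a projective family with smooth total space and reduced simple normal crossing central fibre. We assume that all intersections of components of that fibre are connected. Every projective meromorphic degeneration has such a model after a finite base change. Assume that the fibres $X_t$, $t\ne0$, are connected $n$-folds with trivial canonical bundle. Let $L$ be a line bundle on $\mathcal X$ that is ample on these fibres.

Put $T=\log(1/|t|)$. Let $\omega_t$ be the Ricci-flat Kähler metric in $T^{-1}c_1(L)$, with distance $d_t$ and normalized volume measure $\mu_t$. Let $S$ be the essential skeleton. It is a finite simplicial complex of dimension $m\le n$, with piecewise Euclidean distance $|x-x'|$ and a natural Lebesgue probability measure $\mu$. The degeneration is *maximal* if $m=n$.

**Theorem A.** *Suppose $m=n$. There are a metric $d$ on $S$, a closed set $\Sigma\subset S$, and continuous maps $\rho_t:X_t\to S$ with the following properties.*

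1. *As $t\to0$, we have $\sup_{z,z'}|d_t(z,z')-d(\rho_tz,\rho_tz')|\to0$ and $(\rho_t)_*\mu_t\to\mu$. In particular $(X_t,d_t)\to(S,d)$ in the Gromov–Hausdorff sense. For some $\alpha=\alpha(n)>0$ and some $C$,*
$$C^{-1}|x-x'|^{1/\alpha}\le d(x,x')\le C|x-x'|^{1/2}.\tag{1.1}$$
2. *The set $\Sigma$ has Hausdorff dimension at most $n-2$ for $d$. Its complement $S^{\rm reg}$ is a connected manifold with affine charts whose transition maps lie in $SL_n(\mathbb Z)\ltimes\mathbb R^n$. It carries a smooth metric $g=\frac1{2\pi}D^2\Phi$, where the local potentials $\Phi$ satisfy $\det D^2\Phi=\mathrm{const}$. The space $(S,d)$ is the metric completion of $(S^{\rm reg},g)$, and is a noncollapsed $\mathrm{RCD}(0,n)$ space.*
3. *Over $S^{\rm reg}$, the metrics $\omega_t$ are smoothly asymptotic to the semi-flat metrics defined by $\Phi$. Precisely, $S^{\rm reg}$ is covered by semi-flat charts in the sense of Section 5.*

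**Theorem B.** *Suppose $1\le m\le n$. Every measured Gromov–Hausdorff limit of $(X_t,d_t,\mu_t)$ along a sequence $t_j\to0$ has the form $(S,d,\mu)$, where $d$ satisfies (1.1) and has Hausdorff dimension $m$.*

For a maximal degeneration of simply connected Calabi–Yau threefolds, $S$ is a $3$-sphere [KX], so the metric limit is a $3$-sphere. For a projective toric degeneration with smooth Calabi–Yau general fibre, $S$ is the dual intersection complex $B$ of [GS], so the metric limit is homeomorphic to $B$. We make no assertion about special Lagrangian fibres over $\Sigma$.

### Previous results

The conjecture was known for K3 surfaces and abelian varieties ([GW], [OO] and the references there), and for certain hyperkähler families [GTZ, TZ]. For Fermat hypersurfaces, Y. Li [Li1] proved subsequential convergence to the completion of a Monge–Ampère manifold. Even for that family, [AHJMM] leaves the homeomorphism type of the limit open when $n\ge3$. Some families with $m=1$ are described in [SZ].

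For general families, Li–Tosatti [LT] proved the diameter bounds and Li [Li3] proved convergence of the potentials. Li [Li4], using the bases of Blum–Liu [BL], proved semi-flat asymptotics over an open subset of $S$ of full measure. We use all of these results. They do not determine the topology of the limit, its uniqueness, or the dimension of its singular set. Those are the new statements here.

### Method

The Blum–Liu bases give a compact family $\mathcal U$ of nonnegative functions on $S$. Its members play the role of a convex function minus a supporting affine function. We prove two inequalities for them:

- a Brascamp–Lieb inequality, from Hörmander's estimate;
- a Brunn–Minkowski inequality, from Berndtsson's theorem on direct images.

These analogies are classical, and the point here is that the inequalities hold across the singularities of $S$. They show that each $u\in\mathcal U$ is comparable to a squared distance function, and they give Theorem B.

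At a point with Euclidean tangent cone, the Brascamp–Lieb inequality is asymptotically an equality. This forces the gradient of the potential into the interior of an Okounkov body. Apart from rational subspaces of codimension two, such a point can then be singular only if it lies on a rational hyperplane *and* its gradient lies on a rational hyperplane. This is the shape of the discriminant in [GS], and it gives codimension two.

Our use of Okounkov bodies builds on [WN, Li4]. Székelyhidi [Sz] used RCD theory for the related problem of collapsing holomorphic fibrations.

## 2. Results that we use

Put $dd^c=\frac i\pi\partial\bar\partial$, so that the Riemannian Laplacian is $\Delta=2\pi\operatorname{tr}_{\omega_t}dd^c$. Let $X^{\rm an}$ be the Berkovich space of the generic fibre over $\mathbb C((t))$, with $|t|=e^{-1}$. A *section of level $k$* is a section of $L^k$ that is meromorphic along $t=0$. On $X^{\rm an}$ we write $|\sigma|$ for its norm in the model metric given by $L$. Throughout, $m\ge1$.

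**(F1) The skeleton** [NX, KNX]. The set $S\subset X^{\rm an}$ is a connected subcomplex of the dual complex of $\mathcal X$, of pure dimension $m$. If $m=n$, every $(n-1)$-face lies in exactly two $n$-faces. The stratum $E$ belonging to an $m$-face satisfies $h^0(K_E)\le1$. Indeed, it is birational to a minimal stratum of a minimal dlt model, and there $-K$ is $\mathbb Q$-effective by adjunction.

**(F2) The volume form** [BJ]. Over a small closed disc, the hybrid space $X^{\rm hyb}=X^{\rm an}\sqcup\bigcup_{t\ne0}X_t$ is compact Hausdorff, and $\bigcup X_t$ is dense in it. On this space $\mu_t\to\mu$, and $\mu$ is a positive multiple of Lebesgue measure on each $m$-face.

Near a general point of the stratum $E$ of an $m$-face $\tau$, take coordinates $(z_0,\dots,z_m,s)$ with $t=z_0\cdots z_m$. The functions $y_i=T^{-1}\log|z_i|$, $1\le i\le m$, tend to integral affine coordinates on $\tau$. The holomorphic volume forms can be normalized so that $\int_{X_t}|\Omega_t|^2\sim cT^m$ and
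$$\Omega_t=(1+o(1))\,d\log z_1\wedge\dots\wedge d\log z_m\wedge\Omega_E .$$
Here $\Omega_E\ne0$ is a holomorphic top form on $E$. The estimate is locally uniform for $y$ in the interior of $\tau$ and $s$ in a Zariski open subset of $E$. These regions carry all but an arbitrarily small part of $\mu_t$.

**(F3) The potentials** [BFJ1, BFJ2, BGJKM, Li3]. There is a continuous semipositive metric $\|\cdot\|=|\cdot|e^{-\varphi}$ on $L$ over $X^{\rm an}$ with Monge–Ampère measure $(L^n)\mu$. It is a uniform limit of Fubini–Study metrics. By the domination principle, $\|\sigma\|$ attains its maximum on $S$. The functions $\varphi$ and $k^{-1}\log|\sigma|$, for $\sigma\neq0$ of level $k$, are convex and uniformly Lipschitz on each face of $S$.

By [Li3, Theorem 1.2], there are Hermitian metrics $h_t$ on $L|_{X_t}$, with curvature $T\omega_t$, such that the function
$$v_\sigma=(kT)^{-1}\log|\sigma|_{h_t}\ \text{ on }X_t,\qquad v_\sigma=k^{-1}\log\|\sigma\|\ \text{ on }X^{\rm an}$$
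is continuous at every point of $X^{\rm an}$, as a map $X^{\rm hyb}\to[-\infty,\infty)$.

**(F4) Valuative independence** [BL, Theorem 1.3]. Replace $L$ by a suitable very ample multiple, which only rescales the metrics. Then the sections of each level have a basis $\theta_1,\dots,\theta_N$ with
$$\Big|\sum a_i\theta_i\Big|=\max_i|a_i\theta_i|\quad\text{on }S,\qquad a_i\in\mathbb C((t)).$$
The ratios $|\theta_i/\theta_j|$ are bounded on $S$, so this property survives a $t$-adically small change of basis. We may therefore take the $\theta_i$ convergent. They then give a basis on $X_t$ for small $t$. Fix such bases, and call their elements *theta functions*.

**(F5) Diameter** [LT]. The diameters of $(X_t,d_t)$ are bounded.

**(F6) Weak comparison** [Li4]. Suppose $m=n$, and let $r_{\mathcal X}$ be the retraction of $X^{\rm an}$ onto the dual complex. There is an open set $S^\circ$ of full measure, contained in the open $n$-faces of $S$, such that $\varphi=\varphi\circ r_{\mathcal X}$ on $r_{\mathcal X}^{-1}(S^\circ)$.

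**(F7) Moser's estimates** [SC]. There are $C$ and $b>1$, depending only on $n$, such that on concentric balls of $X_t$,
$$\sup_{B_r}w\le C\big(\operatorname{avg}_{B_{2r}}w_+^2\big)^{1/2}+Cr^2\quad\text{if }\Delta w\ge-2\pi n\text{ on }B_{2r},\tag{2.1}$$
$$\big(\operatorname{avg}_{B_r}w^b\big)^{1/b}\le C\big(\inf_{B_r}w+r^2\big)\quad\text{if }w\ge0,\ \Delta w\le2\pi n\text{ on }B_{2r}.\tag{2.2}$$
These follow from the homogeneous estimates on $X_t\times\mathbb R$ by adding a quadratic function of the last variable.

We also use the Bishop–Gromov inequality freely. Other standard theorems are stated where they are needed.

### The family $\mathcal U$

For a theta function $\theta$ of level $k$, put
$$u_\theta=\max_Sv_\theta-v_\theta .$$
By (F3), $u_\theta\ge0$ on $X^{\rm an}$, and hence $u_\theta\ge-o(1)$ on $X_t$. Moreover
$$dd^cu_\theta=\omega_t-(kT)^{-1}[\operatorname{div}\theta],\qquad\text{so}\quad\Delta u_\theta\le2\pi n.\tag{2.3}$$
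Let $\mathcal U$ be the closure of the functions $u_\theta|_S$ in $C(S)$. It is compact. Its members are uniformly Lipschitz and have minimum $0$. For $u\in\mathcal U$, the function $\varphi-u$ is convex on each face.

**Lemma 2.1.** *We have $\inf_\theta u_\theta=0$ on $X^{\rm an}$. Hence each $x\in S$ is a zero of some $u_x\in\mathcal U$. Also, the function $0$ is a uniform limit on $S$ of finite minima of the $u_\theta$.*

*Proof.* Fix $z\in X^{\rm an}$ and $\delta>0$. Fubini–Study approximation gives a section $\sigma=\sum a_i\theta_i$ with $v_\sigma(z)\ge\max v_\sigma-\delta$. Some term satisfies $|a_i\theta_i|(z)\ge|\sigma|(z)$. By (F4), every term satisfies $|a_i\theta_i|\le|\sigma|$ on $S$. So $u_{\theta_i}(z)\le\delta$ for some $i$. The other assertions follow by compactness. ∎

## 3. A Brunn–Minkowski inequality on the skeleton

The next lemma says that an $L^2$-bounded function with poles along one theta divisor is asymptotically constant.

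**Lemma 3.1.** *Let $\theta=\theta_1,\dots,\theta_N$ be the theta functions of level $k$. Let $t_j\to0$, and let $\sigma_j=\sum_ia_{ij}\theta_i$ on $X_{t_j}$, with $a_{ij}\in\mathbb C$. Suppose that for some $A>0$,*
$$\sup_j\int|\sigma_j/\theta|^2e^{-Au_\theta}\,d\mu_{t_j}<\infty .$$
*Then $a_{1j}$ is bounded, and $\sigma_j/\theta-a_{1j}\to0$ in $\mu_{t_j}$-measure.*

*Proof.* Fix an $m$-face $\tau$ with stratum $E$. Remove from its interior the corner loci of the piecewise affine functions $\log|\theta_i|$, and let $O$ be a component of what remains. Over $O$, each $\theta_i$ has a single dominant monomial in $z_0,\dots,z_m$. Eliminating $z_0$ gives
$$\theta_i/\theta=t^{l_i}z^{\beta_i}\big(g_i(s)+o(1)\big),\qquad l_i\in\mathbb Z,\ \beta_i\in\mathbb Z^m.\tag{3.1}$$
This holds locally uniformly for $y\in O$ and $s$ in a Zariski open set $E^\circ\subset E$.

The $g_i$ that belong to a given value of $\beta_i$ are linearly independent. Otherwise a relation $\sum c_ig_i=0$ would make $\sum c_it^{-l_i}\theta_i$ violate (F4) on $O$. So the functions $e^{\sqrt{-1}\langle\beta_i,\arg z\rangle}g_i(s)$ have a positive definite Gram matrix on the product of $(S^1)^m$ with a small ball in $E^\circ$.

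On any compact region of this kind, $u_\theta\le C_0$ for large $j$, with $C_0$ independent of the region. The hypothesis therefore gives, for every $O'\Subset O$,
$$\sup_j\int_{O'}|a_{ij}t_j^{l_i}|^2e^{2T_j\langle\beta_i,y\rangle}\,dy<\infty .$$
If $\beta_i\ne0$, apply this to a slightly larger set. It shows that the $i$-th term of $\sigma_j/\theta$ tends to zero over $O'$. If $\beta_i=0$, then $a_{ij}t_j^{l_i}$ is bounded, and we pass to a subsequence on which it has a limit $c_i$.

Thus $\sigma_j/\theta$ converges to $G=\sum_{\beta_i=0}c_ig_i$, which is a meromorphic function on $E$. Exhausting $E^\circ$ shows that $\int_E|G\,\Omega_E|^2<\infty$. So $G\,\Omega_E$ is holomorphic, and $G$ is constant by (F1). Since $g_1=1$, linear independence gives $G=c_1=\lim a_{1j}$.

The argument applies to every subsequence and to each of the finitely many sets $O$. The lemma now follows from (F2). ∎

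**Proposition 3.2.** *Let $u\in\mathcal U$, and let*
$$V=\max_{1\le i\le l}\big(a_i(u-u_i)+c_i\big),\qquad a_i\ge0,\quad c_i\in\mathbb R,\quad u_i\in\mathcal U\cup\{0\}.$$
*If $\min_SV\le0$, then $\lambda\mapsto\lambda^m\mu\{V\le1/\lambda\}$ is log-concave and nondecreasing on $(0,\infty)$.*

*Proof.* Fix $A>0$ and put $Z(\lambda)=\int_Se^{-A(\lambda V-1)_+}d\mu$. We first show that $\lambda^mZ(\lambda)$ is log-concave, without using the condition on $\min V$. This assertion is stable under uniform limits of $V$. By Lemma 2.1 we may therefore assume that $u=u_\theta$ and $u_i=u_{\vartheta_i}$, for theta functions of levels $k$ and $k_i$.

The same formula then defines $V$ on $X_t$. The metric $h_t$ cancels, and for suitable constants $c_i'$,
$$TV=\max_i\Big(\frac{a_i}{k_i}\log|\vartheta_i|-\frac{a_i}{k}\log|\theta|-c_i'\log|t|\Big)$$
in any local holomorphic frame of $L$. Put $W=A(\varepsilon TV-1)_+$. For small $\varepsilon>0$, the function $\psi=2\log|\theta|+W$ is a maximum of plurisubharmonic functions on the total space over the punctured disc. So $e^{-\psi}$ is a semipositive singular metric on $L^k$. Define
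$$N_\varepsilon(t)=\min\Big\{\int_{X_t}|\sigma/\theta|^2e^{-W}|\Omega_t|^2\ :\ \sigma=\theta+\sum_{i>1}b_i\theta_i,\ b_i\in\mathbb C\Big\}.$$
The coefficient of $\theta\,\Omega_t$ is a holomorphic section of the dual of the bundle with fibres $H^0(X_t,K_{X_t}\otimes L^k)$. Its squared norm is $1/N_\varepsilon$.

Berndtsson's theorem [Be, Theorem 1.2] says that this direct image bundle is Nakano semipositive for any smooth semipositive metric on $L^k$. In that case the logarithm of the norm of a holomorphic dual section is subharmonic. Our $\psi$ is a decreasing limit of smooth semipositive weights. To see this, add a small multiple of the sum of the squares of a basis to each $|\theta|^2$ and $|\vartheta_i|^2$, and replace $\max$ by $\delta\log\sum e^{\cdot/\delta}$. The corresponding minima increase to $N_\varepsilon$, because the space of sections is finite-dimensional. Hence $-\log N_\varepsilon$ is subharmonic in $t$.

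Now let $\varepsilon\to0$ and $t\to0$ with $\varepsilon T\to\lambda$. We claim that
$$N_\varepsilon(t)\Big/\int_{X_t}|\Omega_t|^2\longrightarrow Z(\lambda).$$
Taking $\sigma=\theta$ gives the upper bound. Since $W\le A'u_\theta+A'$ for some $A'$, the minimizers satisfy the hypothesis of Lemma 3.1. So $\sigma/\theta\to1$ in measure for the minimizers, which gives the lower bound.

The mean of $-\log(\varepsilon^mN_\varepsilon)$ over the circle $|t|=e^{-\lambda/\varepsilon}$ is convex in $\lambda$. By the claim and (F2), it converges to $-\log(c\lambda^mZ(\lambda))$. So $\lambda^mZ(\lambda)$ is log-concave.

Letting $A\to\infty$ proves the first assertion. Since $V$ is Lipschitz and $\min V\le0$, the function $\lambda^m\mu\{V\le1/\lambda\}$ is bounded away from zero for large $\lambda$. A log-concave function with this property is nondecreasing. ∎

**Corollary 3.3.** *(a) For $V$ as above, $\mu\{V\le\frac12\}\ge2^{-m}\mu\{V\le1\}$.*

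*(b) If $u,u'\in\mathcal U$ differ by a constant on a set of positive measure, then $u=u'$.*

*Proof.* Part (a) is the monotonicity. For (b), take $V=u-u'-\min(u-u')$. By log-concavity, $a\mapsto\mu\{V\le a\}$ is continuous for $a>0$. So the constant equals $\min(u-u')$. By symmetry it also equals $\max(u-u')$. Both functions have minimum zero, so they are equal. ∎

## 4. The limit is the skeleton

Fix a sequence $t_j\to0$ such that $X_j=X_{t_j}$ converges in the measured Gromov–Hausdorff sense to a compact space $(Y,d,\mu_Y)$. By (F5), every sequence has such a subsequence. Let $f_j:X_j\to Y$ be Borel Gromov–Hausdorff approximations.

We take limits in $j$ along a fixed nonprincipal ultrafilter. Then every sequence $z_j\in X_j$ has a limit $(z,q)\in X^{\rm an}\times Y$. The measures $(\mathrm{id},f_j)_*\mu_{t_j}$ converge to a measure $\gamma$ on $S\times Y$ with marginals $\mu$ and $\mu_Y$. Its support $\Gamma$ projects onto both factors. We regard subsets of $Y$ as subsets of $S\times Y$ by pullback.

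The constants in Lemma 4.1 and Propositions 4.2–4.4 depend only on $n$.

**Lemma 4.1.** *(a) If $z_j$ has limit $(z,q)$, then $u_\theta(z)\ge\min\{u_\theta(x):(x,q)\in\Gamma\}$.*

*(b) Let $u\in\mathcal U$ satisfy $u\ge a$ on the part of $\Gamma$ over $B(q_0,3r)$. Then for every $(x,q)\in\Gamma$ with $q\in B(q_0,r)$,*
$$\int_{B(q_0,r)}(u-a)\,d\gamma\le C\big(u(x)-a+r^2\big)\,\mu_Y(B(q_0,r)).$$

*Proof.* (a) Let $a$ be smaller than the minimum. For small $r$, we have $u_\theta>a$ on the part of $\Gamma$ over $B(q,3r)$. So the bounded functions $(a-u_\theta)_+$ tend to zero in mean square on $B(z_j,2r)$. By (2.1), $a-u_\theta(z)\le Cr^2$. Now let $r\to0$.

(b) By approximation we may take $u=u_\theta$. Choose centres in $X_j$ converging to $q_0$. By (a), $u_\theta\ge a-o(1)$ on the balls of radius $2r$ about them. Since $(x,q)\in\Gamma$, there are $z_j$ with $f_j(z_j)\to q$ and $u_\theta(z_j)\to u_\theta(x)$. Apply (2.2) and pass to the limit. ∎

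**Proposition 4.2 (Brascamp–Lieb inequality).** *Let $u\in\mathcal U$ and $h>0$. Let $\nu=Z^{-1}e^{-u/h}\gamma$, normalized to have mass one. If $\ell:Y\to\mathbb R$ is $1$-Lipschitz and $\chi\in C^1(\mathbb R)$, then*
$$\operatorname{Var}_\nu\big(\chi(\ell)\big)\le\frac h{2\pi}\int\chi'(\ell)^2\,d\nu .$$

*Proof.* We may take $u=u_\theta$, with $\theta$ of level $k$. The functions
$$\ell_j(z)=\inf_{z'}\big(\ell(f_jz')+d_{t_j}(z,z')\big)$$
are $1$-Lipschitz, and $\ell_j-\ell\circ f_j\to0$ uniformly. Put $w_j=\chi(\ell_j)$.

Give $L^k$ the singular metric $|\sigma/\theta|^2e^{-u_\theta/h}$. By (2.3), its curvature for large $j$ is
$$i\Theta=\frac\pi h\,\omega_{t_j}+\pi\Big(2-\frac1{khT_j}\Big)[\operatorname{div}\theta]\ \ge\ \frac\pi h\,\omega_{t_j}.$$
Apply the Hörmander–Demailly estimate [De] to the $(n,1)$-form $\bar\partial w_j\wedge\theta\,\Omega_{t_j}$. Since $|\bar\partial w_j|^2=\frac12|\nabla w_j|^2$, we obtain a holomorphic section $\sigma_j$ with
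$$\int|w_j-\sigma_j/\theta|^2e^{-u_\theta/h}d\mu_{t_j}\le\frac h{2\pi}\int\chi'(\ell_j)^2e^{-u_\theta/h}d\mu_{t_j}.$$
By Lemma 3.1, $\sigma_j/\theta$ converges in measure to a constant. Fatou's lemma finishes the proof. ∎

**Proposition 4.3.** *For $u\in\mathcal U$ and $(x,q),(x',q')\in\Gamma$, we have $d(q,q')^2\le C\max(u(x),u(x'))$.*

*Proof.* Let $h=r^2>\max(u(x),u(x'))$, and let $\nu$ be as above. Lemma 4.1(b) with $a=0$ and Jensen's inequality give
$$Z\,\nu(B(q,r))\ge c\,\mu_Y(B(q,r)),\tag{4.1}$$
and the same holds at $q'$.

Let $Mr$ be a $\nu$-median of $d(q,\cdot)$. A Poincaré inequality implies exponential concentration [GM]. So Proposition 4.2 gives
$$\nu\{|d(q,\cdot)-Mr|\ge Rr\}\le Ce^{-cR}.\tag{4.2}$$
Half the mass of $\nu$ lies in $B(q,(M+1)r)$, and $e^{-u/h}\le1$. Hence $Z\le2(M+1)^{2n}\mu_Y(B(q,r))$. With (4.1) and (4.2), this yields
$$c(M+1)^{-2n}\le\nu(B(q,r))\le Ce^{-c(M-1)}.$$
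Thus $M\le C$ and $Z\le C\mu_Y(B(q,r))$.

Write $d(q,q')=Rr$. Then (4.1) at $q'$, volume comparison and (4.2) give
$$c(R+1)^{-2n}\le\nu(B(q',r))\le Ce^{-c(R-1-M)}.$$
So $R\le C$. ∎

Taking $x=x'$ and $u=u_x$ shows that $\Gamma$ is the graph of a continuous surjection $f:S\to Y$, with $f_*\mu=\mu_Y$. Pull $d$ back to a pseudometric on $S$. Then
$$d(x,x')^2\le Cu_x(x')\le C'|x-x'|.\tag{4.3}$$
To prove that $f$ is injective, we show that the supersolutions in $\mathcal U$ satisfy a full Harnack inequality.

**Proposition 4.4.** *There is $C_1$ with the following property. If $u'\in\mathcal U$ and $u'\ge a$ on $B(x_0,C_1r)$, then*
$$\sup_{B(x_0,r)}(u'-a)\le C\Big(\inf_{B(x_0,r)}(u'-a)+r^2\Big).$$

*Proof.* Fix $x\in B(x_0,r)$, and put $u=u_x$ and $\delta=u'(x)-a$. By (4.3), the set $\{u\le r^2\}$ lies in $B=B(x_0,Rr)$ for some $R=R(n)\ge1$. Take $C_1=3R$.

Apply Lemma 4.1(b) to $u$ on $B(x,\epsilon r)$, for a small $\epsilon=\epsilon(n)$. It shows that $u\le r^2$ on at least half of that ball. Hence $\mu\{u\le r^2\}\ge c\,\mu(B)$.

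Consider
$$V=\max\Big(\frac u{r^2},\ \frac{u-u'+u'(x)}{\delta+r^2}\Big).$$
We have $V(x)=0$, and $V\le1$ on $\{u\le r^2\}$. Corollary 3.3(a) gives $\mu\{V\le\frac12\}\ge c\,\mu(B)$. The set $\{V\le\frac12\}$ lies in $B$, and on it $u'-a\ge(\delta-r^2)/2$. So the average of $u'-a$ over $B$ is at least $c(\delta-r^2)$.

By Lemma 4.1(b), this average is at most $C(\inf_B(u'-a)+r^2)$. This gives the required bound on $\delta$. ∎

Take $a=0$ in Proposition 4.4 and combine it with Proposition 4.3. We find that
$$C^{-1}d(x,x')^2\le u(x')\le C\,d(x,x')^2\qquad\text{whenever }u\in\mathcal U,\ u(x)=0.\tag{4.4}$$
Taking $a=\inf_{B(x_0,C_1r)}u$ instead gives
$$\operatorname{osc}_{B(x_0,r)}u\le(1-C^{-1})\operatorname{osc}_{B(x_0,C_1r)}u+r^2.$$
By iteration, there is $\alpha=\alpha(n)>0$ such that
$$\operatorname{osc}_{B(x_0,r)}u\le C(r/r')^\alpha\big(\operatorname{osc}_{B(x_0,r')}u+r'^2\big)\qquad(u\in\mathcal U,\ r\le r').\tag{4.5}$$

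So every $v_\theta$ is $\alpha$-Hölder on $S$ with respect to $d$. By (F4), the same is true of every $v_\sigma$, and hence of $\log|F|$ for every nonzero rational function $F$.

Each barycentric coordinate on $S$ is the valuation of a component of the central fibre. Write this component as a difference of two relatively very ample divisors. This expresses the coordinate as a difference of two finite maxima of functions $\log|F|$. Therefore $|x-x'|\le Cd(x,x')^\alpha$. Together with (4.3), this proves (1.1). From now on we identify $Y$ with $S$.

**Lemma 4.5.** *For each $z\in X^{\rm an}$ there is a unique point $\rho(z)\in S$ such that $u_\theta(\rho(z))\le u_\theta(z)$ for all $\theta$. The map $\rho$ is a continuous retraction, and $v_\sigma\le v_\sigma\circ\rho$ for every section $\sigma$.*

*Proof.* There are countably many theta functions. By density, there is a sequence $z_j\in X_{t_j}$, with $t_j\to0$, such that $u_\theta(z_j)\to u_\theta(z)$ for all $\theta$. Applying the preceding results to a subsequence, Lemma 4.1(a) gives existence.

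Suppose $x$ and $x'$ both have the stated property. By Lemma 2.1, some $u_\theta$ is arbitrarily small at both points. Proposition 4.3 then gives $x=x'$.

The graph of $\rho$ is closed, so $\rho$ is continuous. The last assertion follows from (F4) and the ultrametric inequality. ∎

The map $\rho$ does not depend on the sequence $t_j$. Since $S$ is a finite polyhedron, $\rho$ extends continuously to a neighbourhood of $X^{\rm an}$ in $X^{\rm hyb}$. Fix an extension, and let $\rho_t$ be its restriction to $X_t$. By Lemma 4.1(a),
$$\sup_{z\in X_j}d\big(f_j(z),\rho_{t_j}(z)\big)\to0.\tag{4.6}$$
Thus the maps $\rho_{t_j}$ are Gromov–Hausdorff approximations.

The next lemma uses Minty's parametrization of monotone sets.

**Lemma 4.6.** *Let $P$ be a convex polytope in a face of $S$, and let $N\subset P$. Suppose that for each $x\in N$ there are $u\in\mathcal U$ with $u(x)=0$ and a subgradient $p_x$ of $(\varphi-u)|_P$ at $x$. If all the $p_x$ lie in one affine subspace of dimension $l$, then $(N,d)$ is a Lipschitz image of a subset of $\mathbb R^l$.*

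*Proof.* For $x,x'\in N$, inequality (4.4) gives
$$C^{-1}d(x,x')^2\le u(x')\le\varphi(x')-\varphi(x)-\langle p_x,x'-x\rangle.$$
Add the same inequality with $x$ and $x'$ exchanged. Let $\Pi$ be the orthogonal projection onto the direction of the given affine subspace. Then
$$2C^{-1}d(x,x')^2\le\langle p_x-p_{x'},x-x'\rangle\le\tfrac14\big|\Pi(x+p_x)-\Pi(x'+p_{x'})\big|^2.$$
So $x$ is a Lipschitz function of $\Pi(x+p_x)$. ∎

Applied to the faces of $S$, the lemma shows that $(S,d)$ has Hausdorff dimension at most $m$. Its topological dimension is $m$, so equality holds. **This proves Theorem B.**

## 5. Tangent cones

From now on $m=n$. For a ball $O\subset\mathbb R^n$, put
$$\mathcal T_t(O)=\{w\in(\mathbb C^*)^n:T^{-1}\log|w|\in O\},\qquad\zeta=T^{-1}\log w.$$

**Definition.** A *semi-flat chart* consists of an open set $Q\subset S$, a homeomorphism $y:Q\to O$ onto a ball, and holomorphic open embeddings $\iota_t:\mathcal T_t(O)\to X_t$ for all small $t$. We require the following as $t\to0$, locally uniformly over $O$.

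1. $y\circ\rho_t\circ\iota_t-\operatorname{Re}\zeta\to0$.
2. $\iota_t^*\Omega_t/(d\log w_1\wedge\dots\wedge d\log w_n)$ tends to a nonzero constant.
3. $\iota_t^*\omega_t=dd^c\Phi_t$, where $\Phi_t\to\Phi(\operatorname{Re}\zeta)$ with all derivatives in the variables $\zeta$. The function $\Phi$ is smooth and convex, and $\det D^2\Phi$ is a positive constant.
4. The $\rho_t$-preimage of any compact subset of $Q$ lies in the image of $\iota_t$ for small $t$.

Let $S^{\rm reg}$ be the union of all semi-flat charts. It does not depend on the sequence $t_j$.

The following regularity argument is due to Li [Li1, Li2].

**Lemma 5.1.** *Suppose that (1) and (2) hold. Suppose also that $\iota_t^*\omega_t=dd^c\Phi_t$, where $\Phi_t\to\Phi(\operatorname{Re}\zeta)$ locally uniformly and $\Phi$ is strictly convex. Then $Q$ is a semi-flat chart. On $Q$, the metric $d$ is locally the distance of $g=\frac1{2\pi}D^2\Phi$, and $\mu$ is a constant multiple of the volume of $g$.*

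*Proof.* By (2) and (F2), the density of $(dd^c\Phi_t)^n$ in the coordinates $\zeta$ tends to a positive constant. So $\Phi$ is a strictly convex Alexandrov solution of $\det D^2\Phi=\mathrm{const}>0$. Such solutions are smooth [Ca].

On small balls, replace $\zeta_1$ by a primitive of the normalized density of $\Omega_t$. This change of coordinates tends to the identity, and it makes the right side of the complex Monge–Ampère equation constant. Savin's theorem [Sa] gives interior $C^2$ Hölder bounds for solutions that are uniformly close to a smooth solution. Schauder estimates then give (3).

By (3), the torus fibres have diameter $O(1/T)$, and the base metric tends to $g$. Metric balls of a small fixed radius, centred over a compact subset of $O$, stay inside the chart. Together with (1) and (4.6), applied to an arbitrary sequence, this gives (4) and the last assertion. ∎

**Corollary 5.2.** *We have $S^\circ\subset S^{\rm reg}$, with charts given by the coordinates $z_i$ of (F2).*

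*Proof.* Suppose $r_{\mathcal X}(z)=x\in S^\circ$. Then $|\theta|(z)\le|\theta|(x)$ for all $\theta$, and $\varphi(z)=\varphi(x)$. So $\rho(z)=x$, which gives (1). Condition (2) is in (F2). By (F3) and (F6), the local potentials converge uniformly to $\varphi$.

Finally, $\varphi$ is strictly convex on the open faces. Indeed, by (4.4) the convex function $\varphi-u_x$ touches $\varphi$ from below only at $x$. ∎

Call $x\in S$ *Euclidean* if every tangent cone of $(S,d)$ at $x$ is $\mathbb R^n$.

**Proposition 5.3.** *The measure $\mu$ is a constant multiple of $\mathcal H^n$, and $(S,d,\mathcal H^n)$ is an $\mathrm{RCD}(0,n)$ space. In particular $\mu(B(x,r))\le Cr^n$. The non-Euclidean points form a set of Hausdorff dimension at most $n-2$.*

*Proof.* The limit $(S,d,\mu)$ is an $\mathrm{RCD}(0,2n)$ space. On such a space, test functions satisfy the improved Bochner inequality $\mathbf\Gamma_2(w)\ge|\operatorname{Hess}w|^2\mu$ [Gi, §3.3].

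On the open set $S^\circ$, which has full measure, the space is a Riemannian $n$-manifold with a locally constant multiple of its volume. So $\Delta w=\operatorname{tr}\operatorname{Hess}w$ almost everywhere, and $|\operatorname{Hess}w|^2\ge(\Delta w)^2/n$. This is the Bochner inequality of dimension $n$, which implies $\mathrm{RCD}(0,n)$ [EKS].

We also have $\mu\ll\mathcal H^n$. On a compact $\mathrm{RCD}(0,n)$ space this forces $\mu=c\mathcal H^n$ [Ho].

By [DG], the volume bound holds. Also by [DG], outside a set of Hausdorff dimension at most $n-2$, each point is Euclidean or has a half-space as a tangent cone. In the second case, [BNS] gives an open subset of $S$ homeomorphic to a manifold with nonempty boundary. This is impossible, since (F1) implies $H_n(S,S\setminus\{x\};\mathbb Z/2)\ne0$ for every $x$. ∎

**Proposition 5.4.** *Let $x$ be Euclidean and let $r_i\to0$, so that $(S,d/r_i,x)\to(\mathbb R^n,0)$. Let $u_i\in\mathcal U$ have zeros that converge to $e\in\mathbb R^n$ in this blow-up. Then $u_i/r_i^2$ converges locally uniformly to $\pi|y-e|^2$.*

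*Proof.* By (4.4) and (4.5), a subsequence converges locally uniformly to a continuous function $w$ comparable to $|y-e|^2$. The renormalized measures converge to Lebesgue measure. Let $\nu$ be the probability measure proportional to $e^{-w}dy$.

Apply Proposition 4.2 with $h=r_i^2$ to $1$-Lipschitz approximations of the coordinate functions. The tails are controlled by (4.4) and volume comparison. Writing $a$ for the barycentre of $\nu$, we obtain
$$\int|y-a|^2d\nu\le\frac n{2\pi}.\tag{5.1}$$

Next we show that $\Delta w\le2\pi n$ in the sense of distributions. Approximate $u_i$ within $r_i^3$ by some $u_{\theta_i}$. Choose a diagonal sequence of rescaled manifolds $X_j$ that converges to $\mathbb R^n$, and on which $u_{\theta_i}/r_i^2\to w$ locally in measure.

On large balls in these manifolds there are harmonic maps $b$ to $\mathbb R^n$ that converge to the identity [CC1]. They have bounded gradient, and $\langle\nabla b_k,\nabla b_l\rangle\to\delta_{kl}$ in mean. Test the supersolutions $\min(u_{\theta_i}/r_i^2,M)$ against $\eta\circ b$, where $0\le\eta\in C_c^\infty(\mathbb R^n)$ and $M$ is large. In the limit, $\int w\,\Delta\eta\le2\pi n\int\eta$.

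A locally bounded supersolution lies in $W^{1,2}_{\rm loc}$. Testing against $e^{-w}$, with cutoffs, gives $\int|\nabla w|^2d\nu\le2\pi n$. Integration by parts gives $\int\langle y-a,\nabla w\rangle\,d\nu=n$. With (5.1), we get
$$\int|\nabla w-2\pi(y-a)|^2d\nu\le2\pi n-4\pi n+2\pi n=0.$$
So $w=\pi|y-a|^2+\mathrm{const}$. Since $w$ attains its minimum $0$ at $e$, the result follows. ∎

## 6. Affine coordinates near Euclidean points

A *rational hyperplane* of an $n$-face is the zero set of a nonconstant integral affine function. Fix a Euclidean point $x$ that lies on at most one rational hyperplane $P$ of an $n$-face containing it.

If $x$ lies on none, let "the side" mean that face. Otherwise, by (F1), a neighbourhood of $x$ in $S$ consists of two half-balls meeting along $P$, and we choose one of them as "the side".

On a face, each function $\log|\sigma|$ is a finite maximum of integral affine functions. So it is affine near $x$ on the side. For $\theta$ of level $k$, write its gradient there as $kp_\theta\in\mathbb Z^n$. Theta functions of the same level have distinct gradients, by the linear independence in the proof of Lemma 3.1. For $u\in\mathcal U$, put $\hat u=u-u(x)$.

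Let $\theta,\theta'$ have levels $k,k'$, and expand a product $\theta^a\theta'^{a'}$ in the theta basis. By (F4), every term is bounded by the product on $S$. One term, a multiple of some $\theta''$, has the same norm as the product near $x$ on the side. With $s=a'k'/(ak+a'k')$, this means
$$p_{\theta''}=(1-s)p_\theta+sp_{\theta'},\qquad\hat u_{\theta''}\ge(1-s)\hat u_\theta+s\hat u_{\theta'}\ \text{ on }S.\tag{6.1}$$
Taking minima over $S$ gives
$$u_{\theta''}(x)\le(1-s)u_\theta(x)+s\,u_{\theta'}(x).\tag{6.2}$$

Let $\mathcal G\subset\mathbb R^n\times\mathcal U$ be the closure of the set of pairs $(p_\theta,u_\theta)$. It is compact, and it projects onto $\mathcal U$. By compactness, any two elements of $\mathcal G$ have an *interpolant* in $\mathcal G$ satisfying (6.1) and (6.2), for each $s\in[0,1]$. So the sets
$$K=\{p:(p,u)\in\mathcal G\text{ for some }u\},\qquad K_h=\{p:(p,u)\in\mathcal G\text{ for some }u\text{ with }u(x)\le h\}$$
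are compact and convex, and $K_0=\bigcap_{h>0}K_h$ is nonempty.

The pairs $(k,kp_\theta)$ form a semigroup. It generates the group $\mathbb Z^{n+1}$, because rational functions realize all integral gradients. The same holds for the subsemigroup defined by $u_\theta(x)<h$. Indeed, any element moves into it after adding a large multiple of one of its elements.

We use two standard facts about such semigroups [KK]. Here the Okounkov body is the closure of the set of normalized gradients.

- The number of elements of level $k$, divided by $k^n$, tends to the volume of the Okounkov body.
- Given a compact subset of the interior of the body, every point of $\frac1k\mathbb Z^n$ in it comes from an element of level $k$, once $k$ is large.

**Lemma 6.1.** *For $h>0$, we have $0<\operatorname{vol}K_h\le Ch^{n/2}$.*

*Proof.* By (6.2), $K_h$ contains a small homothetic copy of $K$, so its volume is positive.

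For the upper bound we use [BGJKM, Theorem B]. For a continuous function $F\ge0$ on $X^{\rm an}$, let $M_k(F)$ be the $\mathbb C[[t]]$-lattice of formal sections of level $k$ with $v_\sigma\le F$. That theorem states that
$$\limsup_k\frac{n!}{k^{n+1}}\operatorname{length}\big(M_k(\varepsilon F)/M_k(0)\big)=\varepsilon(L^n)\int F\,d\mu+o(\varepsilon).$$
Take $F=\eta\circ\rho$, where $0\le\eta\le1$ is continuous, equal to $1$ on $B(x,2r)$, and supported in $B(x,3r)$. By Lemma 4.5, the inequality $v_\sigma\le\varepsilon F$ can be tested on $S$. By (F4), both lattices are then diagonal in the theta basis. So the length equals
$$\sum_\theta\Big(k\min_S(u_\theta+\varepsilon\eta)+O(1)\Big).$$

Choose $r=C\sqrt h$ so that $u_\theta(x)<2h$ forces the zero of $u_\theta$ to lie in $B(x,r)$. For all such $\theta$, (4.4) gives $\min_S(u_\theta+\varepsilon\eta)=\varepsilon$ once $\varepsilon\le cr^2$. For the other $\theta$ the minimum is nonnegative. Letting $\varepsilon\to0$, we obtain
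$$\operatorname{vol}K_h\le\lim_kk^{-n}\#\{\theta\text{ of level }k:u_\theta(x)<2h\}\le C\mu(B(x,3r))\le Ch^{n/2}.\qquad∎$$

**Proposition 6.2.** *The set $K_0$ lies in the interior of $K$.*

*Proof.* Suppose not. Translate so that $0\in K_0\cap\partial K$, and choose a unit linear form $\lambda$ with $\lambda\ge0$ on $K$. Put $\delta_h=\max_{K_h}\lambda>0$, and fix $s\in(0,\frac14)$. We claim that for all small $h$:

(i) $sK_h\subset K_{2s^2h}$;

(ii) $K_{2s^2h}$ contains a point at which $\lambda\ge\delta_h/2$.

To see this, blow up at $x$ with scale $\sqrt h$, along any sequence $h\to0$. Consider two elements of $\mathcal G$ whose functions have zeros converging to $e_0$ and $e_1$. Let $u$ be the function of an interpolant with parameter $s'$. By (6.2) and (4.4), its zero subconverges to some point $e$. By Proposition 5.4, the inequality in (6.1) becomes
$$|y|^2-2\langle y,e\rangle\ge|y|^2-2\langle y,(1-s')e_0+s'e_1\rangle\qquad\text{for all }y\in\mathbb R^n.$$
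So $e=(1-s')e_0+s'e_1$, and $u(x)/h\to\pi|e|^2$.

For (i), interpolate between $0\in K_0$ and a point of $K_h$, with $s'=s$. Here $e_0=0$ and $\pi|e_1|^2\le1$. So $u(x)\le s^2h+o(h)$.

For (ii), start with a point of $K_h$ at which $\lambda=\delta_h$, and let $e_0$ be the limit of the corresponding zeros. By Lemma 2.1 there are elements of $\mathcal G$ whose zeros converge to $-e_0$. The interpolants with $s'=\frac12$ have $u(x)=o(h)$. They also have $\lambda\ge\delta_h/2$, because $\lambda\ge0$ on $K$. This proves the claim.

Some slice $\{\lambda=\mathrm{const}\}$ of $K_h$ has $(n-1)$-volume at least $\operatorname{vol}(K_h)/\delta_h$. Scale it by $s$, and form the cone over it whose apex is the point in (ii). This cone lies in $K_{2s^2h}$ and has height at least $\delta_h/4$. Therefore
$$\frac{\operatorname{vol}K_{2s^2h}}{(2s^2h)^{n/2}}\ge\frac1{4n\,2^{n/2}s}\cdot\frac{\operatorname{vol}K_h}{h^{n/2}} .$$
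Choose $s$ so small that the first factor on the right exceeds $2$. Iterating the inequality contradicts Lemma 6.1. ∎

**Lemma 6.3.** *For small $h>0$ there are an open convex set $U\supset K_0$ and a homeomorphism $p\mapsto u^p$ from $U$ onto $\{u\in\mathcal U:u(x)<h\}$, with the following properties.*

*(a) For each $x'\in S$, the function $\hat u^p(x')$ is concave in $p$.*

*(b) On a fixed neighbourhood of $x$ in the side, $\varphi-u^p$ is affine with gradient $p$.*

*(c) If $p\in\frac1k\mathbb Z^n$ lies in a given compact subset of $U$ and $k$ is large, then $u^p=u_\theta$ for some $\theta$ of level $k$.*

*Proof.* Every rational point $p\in\operatorname{int}K$ equals $p_\theta$ for some $\theta$. By Corollary 3.3(b), the function $u^p:=u_\theta|_S$ depends only on $p$.

By (6.1), the functions $p\mapsto\hat u^p(x')$ are concave. They are uniformly bounded, so they are locally Lipschitz in $p$, uniformly in $x'$. Hence $u^p$ extends continuously to $\operatorname{int}K$, and the part of $\mathcal G$ over $\operatorname{int}K$ is its graph.

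By Proposition 6.2, $K_h\subset\operatorname{int}K$ for small $h$. Put $U=\{p\in\operatorname{int}K:u^p(x)<h\}$. This gives surjectivity, (a) and (c).

Choose finitely many rational points of $\operatorname{int}K$ whose convex hull contains $K_h$. Property (b) holds for these points on a common neighbourhood of $x$ in the side. Put $c^p=\varphi-u^p$. For $p\in U$ and $x'$ in that neighbourhood, convexity of $c^p(x')-c^p(x)$ in $p$ gives
$$c^p(x')-c^p(x)\le\langle p,x'-x\rangle.$$
Convexity of $c^p$ on the face gives the reverse inequality, first for rational $p$ and then for all $p$ by continuity. This proves (b). It also shows that $p$ is a continuous function of $u^p$. ∎

We now define an exceptional set $N\subset S$. It is the union, over all $n$-faces $\tau$, of the following countably many sets:

- the intersections of two distinct rational hyperplanes in $\tau$;
- the sets $N(P,\xi,a)$, where $P$ is a rational hyperplane, $\xi\ne0$ is an integral vector tangent to $P$, and $a\in\mathbb Q$.

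Here $x\in P\cap\tau$ belongs to $N(P,\xi,a)$ if there are $u\in\mathcal U$ with $u(x)=0$ and a subgradient $p$ of $(\varphi-u)|_{P\cap\tau}$ at $x$ such that $\langle p,\xi\rangle=a$. Lemma 4.6 gives
$$\dim_{\mathcal H}(N,d)\le n-2.\tag{6.3}$$

**Proposition 6.4.** *Let $x\notin N$ be Euclidean. There are a neighbourhood $Q$ of $x$, an open embedding $y:Q\to\mathbb R^n$, an open convex set $U\subset\mathbb R^n$, and a continuous family $u^p\in\mathcal U$ for $p\in U$, such that:*

- **(C1)** *On each of at most two pieces of $Q$, the map $y$ is an integral affine coordinate system of a face, up to translation.*
- **(C2)** *For $p,p'\in U$, the function $u^p-u^{p'}+\langle p-p',y\rangle$ is constant on $Q$.*
- **(C3)** *Each point of $Q$ is the zero of $u^p$ for some $p$ in a fixed compact subset of $U$.*
- **(C4)** *Property (c) of Lemma 6.3 holds.*

*Proof.* If $x$ lies on no rational hyperplane, use the coordinates of the face and Lemma 6.3. Property (C3) follows from (4.4) after shrinking $Q$.

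Otherwise $x$ lies on exactly one rational hyperplane $P$. Apply Lemma 6.3 to both sides, with the same $h$. This gives two parametrizations of the same subset of $\mathcal U$, by open convex sets $U^+$ and $U^-$. Let $J:U^+\to U^-$ be the transition homeomorphism. We use the plus side to define $u^p$ and $K_0$.

The covectors $p$ and $J(p)$ agree on vectors tangent to $P$, since $\varphi-u^p$ is continuous. Fix an integral vector $\xi^-$ pointing into the minus side, and put $G(p)=\langle J(p),\xi^-\rangle$. By (a) and (b), $G$ is convex. By (c), on compact sets and for large $k$, both $J$ and $J^{-1}$ preserve $\frac1k\mathbb Z^n$.

It follows that $G$ is locally piecewise affine, by an integrality argument as in [Ke]. Let $p$ be a point where $G$ is differentiable, and let $\beta_k/k\to p$ with $\beta_k\in\mathbb Z^n$. For the standard basis vectors $\epsilon_i$, the integers
$$kG\big((\beta_k+\epsilon_i)/k\big)-kG(\beta_k/k)$$
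converge to $\partial_iG(p)$, by convexity. So the gradient of $G$ is integral wherever it exists, and locally it takes finitely many values. Thus $G$ is locally a finite maximum of affine functions with integral slopes and rational constant terms.

Hence $J$ is locally piecewise affine. Its linear parts and their inverses are integral, so they have determinant $\pm1$. Since $J$ is a homeomorphism, the sign is the same on all pieces.

The Jacobian of $J$ is a fixed nonzero multiple of the derivative of $G$ along the conormal of $P$. So this derivative is the same on all pieces. Two adjacent affine pieces of $G$ therefore differ by $\langle p,\xi\rangle-a$, where $a\in\mathbb Q$ and $\xi\neq0$ is an integral vector *tangent to $P$*.

Because $x\notin N$, the set $K_0$ meets none of the walls $\langle p,\xi\rangle=a$. Since $K_0$ is compact and convex, $J$ is affine on a convex neighbourhood $U$ of $K_0$. Let $A\in GL_n(\mathbb Z)$ be its linear part. Define $y(x')=x'-x$ on the plus side and $y(x')=A^{\mathsf T}(x'-x)$ on the minus side. The two formulas agree on $P$. Properties (C1), (C2) and (C4) are immediate, and (C3) follows from (4.4) after shrinking $Q$.

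It remains to show that $y$ is injective. Suppose $y(x')=y(x'')$, and choose $u^{p'}$ and $u^{p''}$ vanishing at $x'$ and $x''$ respectively. By (C2),
$$-u^{p''}(x')=u^{p'}(x'').$$
Both sides must vanish, so $x'=x''$ by (4.4). By invariance of domain, $y$ is an open embedding. ∎

## 7. Smooth convergence in the affine coordinates

**Proposition 7.1.** *If $Q$ has properties (C1)–(C4), then $Q\subset S^{\rm reg}$.*

These properties do not involve the sequence $t_j$. So we may prove assertions "for all small $t$" by working along an arbitrary sequence, as in Section 4. We say that $z\in X_t$ lies *over* $\rho_t(z)$.

*Proof.* In Steps 1 and 2, let $\theta$ be a theta function with $u_\theta|_S=u^{p_1}$ for a rational point $p_1\in U$. Let $H_j\subset X_j$ be its divisor, and write $\omega=\omega_{t_j}$.

**Step 1: the divisor has no limiting mass over $Q$.** By (2.3), the positive measure
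$$\kappa_j=(2\pi n-\Delta u_\theta)\,\mu_{t_j}$$
is a fixed multiple of $T_j^{n-1}[H_j]\wedge\omega^{n-1}$. Its total mass is $2\pi n$. Let $\kappa$ be the limit of its pushforwards to $S$.

Fix a small rational number $s>0$ such that $p_2=(p-sp_1)/(1-s)$ lies in $U$ for all $p$ near the compact set in (C3). Let $B(x',3r)\subset Q$. By (C3) and (4.4), there is such a rational $p$ with $0\le u^p\le Cr^2$ on $B(x',3r)$. Choose a theta function $\theta'$ with $u_{\theta'}|_S=u^{p_2}$. By (C2), there is a constant $a$ such that the function
$$w=su_\theta+(1-s)u_{\theta'}-a$$
restricts to $u^p$ on $Q$.

By [CC1], there are cutoff functions $0\le\eta_j\le1$ on $X_j$ with $|\Delta\eta_j|\le Cr^{-2}$, equal to $1$ over $B(x',r)$ and supported over $B(x',2r)$. Since $\Delta u_{\theta'}\le2\pi n$,
$$s\int\eta_j\,d\kappa_j\le\int\big(2\pi n\,\eta_j-w\,\Delta\eta_j\big)\,d\mu_{t_j}.$$
By (2.2), $w$ is uniformly integrable. Passing to the limit gives $\kappa(B(x',r))\le Cs^{-1}\mu(B(x',r))$. By the Vitali covering lemma, $\kappa\ll\mu$ on $Q$.

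On the other hand, remove the corner locus of $\log|\theta|$ from $S^\circ$. By Corollary 5.2, $\theta$ has no zeros over any compact subset of the remainder when $t$ is small. So $\kappa$ vanishes on an open set of full $\mu$-measure. Hence $\kappa(Q)=0$.

**Step 2: $\theta$ has no zeros over compact subsets of $Q$ for small $t$.** Suppose that points $z_j\in H_j$ have a limit $z$ with $\rho(z)\in Q$. Take a small $h>0$, and use Lemma 2.1 to choose $\vartheta$ with $u_\vartheta(z)<h/2$. The function $b=(h-u_\vartheta)_+$ is bounded and $\omega$-plurisubharmonic. By Lemma 4.5 and Proposition 4.3, it is supported over $B(\rho(z),C\sqrt h)\Subset Q$. So Step 1 gives
$$T_j^{n-1}\int_{H_j}b\,\omega^{n-1}\to0.\tag{7.1}$$

Embed $X_j$ in projective space by the theta functions of level one. Let $(s_i)$ be an orthonormal basis of the linear forms vanishing at $z_j$, and put
$$\psi_j=(2T_j)^{-1}\log\sum|s_i|^2_{h_{t_j}}.$$
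This function is $\omega$-plurisubharmonic. By (F3),
$$\psi_j=T_j^{-1}\log\operatorname{dist}_{FS}(\cdot,z_j)+O(1).$$

There is $M$ such that $b\ge h/4$ on $\{\psi_j<-M\}$ for almost all $j$, in the sense of the ultrafilter. Otherwise there would be points $z_j'$ with $u_\vartheta(z_j')\ge3h/4$ whose Fubini–Study distance from $z_j$ is $O(|t_j|^M)$ for every $M$. Such points have the same hybrid limit $z$, which contradicts $u_\vartheta(z)<h/2$.

Put $\psi=\max(\psi_j,-M-1)$ and $\omega'=\omega+dd^c\psi$. The Lelong number of $H_j$ at $z_j$ is at least one. So by Stokes' theorem, $[H_j]\wedge\omega'^{\,n-1}$ has mass at least $T_j^{1-n}$ on $\{\psi_j<-M\}$. Therefore
$$T_j^{n-1}\int_{H_j}b^n\,\omega'^{\,n-1}\ge(h/4)^n.\tag{7.2}$$

For $l\ge1$ we have $dd^cb^{l+1}\ge-(l+1)b^l\omega$. The functions $\psi$ are uniformly bounded. So for any closed positive current $R$ of bidimension $(1,1)$,
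$$\int b^{l+1}\omega'\wedge R=\int b^{l+1}\omega\wedge R+\int(\psi-\sup\psi)\,dd^cb^{l+1}\wedge R\le C\int b^l\,\omega\wedge R.$$
Applying this $n-1$ times bounds the left side of (7.2) by a constant times the left side of (7.1). This is a contradiction.

**Step 3: the chart.** By (C4), for large $k$ there are $\beta\in\mathbb Z^n$ and theta functions $\theta_0,\dots,\theta_n$ of level $k$ that correspond to the points $\beta/k$ and $(\beta+\epsilon_i)/k$ of $U$. Put $w_i=\theta_i/\theta_0$. By (C2), after translating $y$, we have $\log|w_i|=y_i$ on $Q$.

By Step 2, $\Delta u_{\theta_i}=2\pi n$ over compact subsets of $Q$. By (2.1), (2.2) and the Cheng–Yau gradient estimate, the functions $u_{\theta_i}$ are uniformly bounded and equicontinuous there. The differences $u_{\theta_i}-u_{\theta_i}\circ\rho_t$ tend to zero in measure, and hence uniformly over compact subsets of $Q$. In particular,
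$$T^{-1}\log|w|-y\circ\rho_t\to0.\tag{7.3}$$

Take an open set $Q_1\Subset Q$ and a ball $O\Subset y(Q_1)$. Let $W_t$ be the set of points over $Q_1$ at which $T^{-1}\log|w|\in O$. By (7.3), the holomorphic map $w:W_t\to\mathcal T_t(O)$ is proper for small $t$. Its fibres are finite, because the Kähler form $\omega_t=dd^cu_{\theta_0}$ is exact on $W_t$.

To compute its degree, look over a small ball in $S^\circ\cap y^{-1}(O)$ that avoids the corner loci of the functions $\log|\theta_i|$. By Corollary 5.2, all preimages lie in the coordinate chart of (F2). There, by (3.1) and (C1),
$$w_i=c_it^{l_i}z^{\beta_i}(1+o(1)),$$
where $c_i\neq0$ and the $\beta_i$ form a basis of $\mathbb Z^n$. So the degree is one, and $w$ is biholomorphic. Let $\iota_t$ be its inverse. Condition (1) for a semi-flat chart is (7.3).

Write
$$\iota_t^*\Omega_t=\Big(\sum_{\beta'}a_{\beta'}w^{\beta'}\Big)\,d\log w_1\wedge\dots\wedge d\log w_n.$$
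Since $\int|\Omega_t|^2\le CT^n$,
$$\sum_{\beta'}|a_{\beta'}|^2\int_Oe^{2T\langle\beta',y\rangle}dy\le C.$$
So the sum of the nonconstant terms tends to zero over compact subsets of $O$. Evaluating over the small ball above, and using (F2), shows that $a_0$ tends to a nonzero constant. This is condition (2).

Finally, the potentials $u_{\theta_0}\circ\iota_t$ converge uniformly to $\Phi(\operatorname{Re}\zeta)$, where $\Phi=u_{\theta_0}\circ y^{-1}$. By (C2), (C3) and (4.4), at each point $\Phi$ has a supporting affine function that touches it only there. So $\Phi$ is strictly convex, and Lemma 5.1 applies. ∎

## 8. Proof of Theorem A

Put $\Sigma=S\setminus S^{\rm reg}$. This is a closed set that does not depend on any sequence. Let $d$ be any subsequential limit metric. By Propositions 6.4 and 7.1, every point of $\Sigma$ is non-Euclidean or belongs to $N$. Proposition 5.3 and (6.3) give
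$$\dim_{\mathcal H}(\Sigma,d)\le n-2 .$$

Since $\mu(B(x,r))\le Cr^n$, the set $\Sigma$ has zero codimension-one measure in the sense of Cheeger–Colding. By [CC2, §3], any point outside such a closed set is joined to almost every other point by a minimizing geodesic that avoids the set. So $S^{\rm reg}$ is connected, and the restriction of $d$ to it is the length metric of $g$. As $S^{\rm reg}$ is dense, $(S,d)$ is the completion of $(S^{\rm reg},g)$.

Neither $S^{\rm reg}$ nor $g$ depends on the sequence, so $d$ does not either. Therefore the whole family converges. Assertion (1) follows from (4.6), (F2) and Theorem B.

Consider two overlapping semi-flat charts, with torus coordinates $w$ and $w'$. On a small tube of the first chart, $w_i'$ is a nowhere vanishing holomorphic function. So the average of $T^{-1}\log|w_i'|$ over the tori of that tube is an affine function of $y$ with integral slope. It converges to $y_i'$. By symmetry, the transition maps lie in $GL_n(\mathbb Z)\ltimes\mathbb R^n$.

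The limiting constants in condition (2) for two overlapping charts differ by the determinant of the transition map. Since $S^{\rm reg}$ is connected, they all agree up to sign. Inverting one coordinate where necessary makes them equal, and then the transition maps lie in $SL_n(\mathbb Z)\ltimes\mathbb R^n$. Together with Proposition 5.3, this proves assertion (2). Assertion (3) holds by the definition of $S^{\rm reg}$. ∎
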